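\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\bM{\mathbf M}\def\vep{\varepsilon}
\def\re{\operatorname{Re}}\def\tr{\operatorname{tr}}\def\supp{\operatorname{supp}}

\title[Zeta functions of Lorenz attractors]{The zeta function and the prime orbit theorem for Lorenz attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ruelle zeta function of every isolated sectional-hyperbolic set of a $C^\infty$ flow with two-dimensional center-unstable bundle extends meromorphically to $\re s>0$. This includes the classical Lorenz attractor. The half-plane is optimal: for a generic geometric Lorenz attractor, the imaginary axis is a natural boundary. We also prove the prime orbit theorem for Lorenz attractors of any dimension, for an open and dense set of $C^1$ vector fields.
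\end{abstract}
\maketitle

\section{Introduction and statement}

The Lorenz attractor \cite{Lo} is the basic example of a chaotic flow whose periodic orbits accumulate on a singularity. Pacifico, Yang and Yang \cite{PYY22,PYY25} proved that, open and densely, such attractors have a unique measure of maximal entropy. For Axiom A flows, uniqueness is the first step in a much finer theory of periodic orbits. Its two central results are the prime orbit theorem \cite{Mar,PP} and the meromorphic continuation of the zeta function to $\mathbb C$, asked for by Smale \cite{Sm} and proved in \cite{GLP,DZ,DG}. This paper studies what becomes of these results in the presence of singularities.

Let $X$ be a $C^1$ vector field on a closed Riemannian manifold $\bM$ of dimension $d$, with flow $\varphi_t$. A compact invariant set $\Lambda$ is \emph{isolated} if it is the maximal invariant set of a compact neighborhood $U$. It is \emph{sectional-hyperbolic} if its singularities are hyperbolic and it has a dominated splitting $E^s\oplus E^{cu}$, where $E^s$ is uniformly contracted and the area of every $2$-plane in $E^{cu}$ is uniformly expanded. By a \emph{Lorenz attractor} we mean a transitive, attracting, sectional-hyperbolic set containing a singularity.

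Write $T_\gamma$ for the period of a periodic orbit $\gamma\subset\Lambda$. For $\phi:\bM\to\RR$ and large $\re s$, put
\[
\zeta_\phi(s)=\prod_{\gamma}\Big(1-e^{\int_\gamma\phi\,dt-sT_\gamma}\Big)^{-1},\qquad \zeta=\zeta_0 .
\]
Let $\beta(\phi)$ be the maximum of $\int\phi\,d\nu$ over the invariant probability measures $\nu$ on $\Lambda$.

\begin{main}\label{A}
Let $\Lambda$ be an isolated sectional-hyperbolic set of a $C^\infty$ vector field, with $\dim E^{cu}=2$, and let $\phi$ be $C^\infty$. Then $\zeta_\phi$ extends meromorphically to $\re s>\beta(\phi)$. In particular, $\zeta$ extends meromorphically to $\re s>0$.
\end{main}

The theorem requires no genericity, transitivity, non-resonance, or smoothness of the stable foliation. It covers every smooth singular-hyperbolic attractor in dimension three, hence the attractor of the Lorenz equations \cite{Tu}. The next theorem shows that the half-plane cannot be enlarged, so Smale's question has a negative answer for Lorenz flows.

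\begin{main}\label{B}
Let $\mathcal U$ be an open set of $C^\infty$ vector fields for which $U$ isolates a sectional-hyperbolic set with $\dim E^{cu}=2$ and exactly one singularity. Suppose that, for a dense subset of $\mathcal U$, this set contains a homoclinic loop of the singularity. Then, for a residual subset of $\mathcal U$, the function $\zeta$ has no meromorphic continuation across any point of the imaginary axis.
\end{main}

Geometric Lorenz attractors satisfy these hypotheses: Shi, Tian and Wang \cite[Theorem A and the remark after it]{STW} proved that they form a $C^\infty$ open set in which homoclinic loops are dense. Theorem~\ref{B} does not decide whether the natural boundary occurs at the classical parameter values.

Our last theorem allows any dimension of $E^{cu}$ and needs only $C^1$ regularity. Its hypothesis is the one under which uniqueness is proved in \cite[Theorem C]{PYY25}:
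\begin{itemize}
\item[(H)] there is a periodic orbit $\gamma_*\subset\Lambda$ such that $W^s(\gamma_*)$ is dense in $\Lambda$ and the strong stable leaf of every regular point of $\Lambda$ meets $W^u(\gamma_*)$ transversally.
\end{itemize}

\begin{main}\label{C}
Let $\Lambda$ be a Lorenz attractor of a $C^1$ vector field which satisfies \textup{(H)}, and let $h$ be its topological entropy. Then
\[
\#\{\gamma\subset\Lambda:\ T_\gamma\le T\}\sim\frac{e^{hT}}{hT}\qquad (T\to\infty).
\]
\end{main}

There is no mixing assumption; the singularity forces the periods to be non-arithmetic. By \cite{PYY25}, (H) holds open and densely, and also for the Lorenz equations. Therefore:

\begin{maincor}
For an open and dense set of $C^1$ vector fields on $\bM$, the prime orbit theorem holds on every Lorenz attractor.
\end{maincor}

The closest result to Theorem~\ref{C} is due to Pacifico, Yang, Yang and Zheng \cite{PYYZ}. They determine the count up to a bounded factor and leave the asymptotic open; their theorem is an input to ours. Related recent work includes the coding of singular flows \cite{LL} and a prime orbit theorem for surface diffeomorphisms \cite{LT}. Theorems~\ref{A} and~\ref{B} have precedents for interval maps: continuation for weights of bounded variation \cite{BK}, and natural boundaries for $\beta$-transformations \cite{FLP}. These do not apply here, since collapsing stable leaves generally gives a return time which is unbounded and only locally H\"older.

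We use several known ideas: cross coordinates, which go back to Shilnikov and were applied to determinants by Rugh \cite{Ru}; the triangular splitting of frequencies of Baladi and Tsujii \cite{BT}; and Liao's scaled Poincar\'e flow and hyperbolic times, as in \cite{GY,PYY25}. The main new tool for Theorem~\ref{A} is a random decomposition of orbits into hyperbolic segments which has smooth weights and counts every closed orbit exactly once. Theorem~\ref{C} comes from a convolution identity, reminiscent of Selberg's formula for primes, obtained by splitting and joining closed orbits.

Below, a \emph{closed orbit} $\gamma$ is a periodic orbit traversed $j_\gamma\ge1$ times, and $T_\gamma$ is its total length. The pair $(z,T)$ denotes the orbit segment $\varphi_{[0,T]}(z)$.

\section{A criterion for the continuation of dynamical determinants}

Take finitely many discs with coordinates $(x,y)\in\RR\times\RR^{d-2}$. A \emph{box} is the product of an open ball in $x$ and an open ball in $y$. Consider countably many maps $P_a$, each from an open subset of a disc into a disc, given by
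\[
P_a\big(A_a(x,y),y\big)=\big(x,B_a(x,y)\big),\qquad (x,y)\in Q_a .
\]
Here $Q_a$ is a box, $(A_a,B_a)$ is $C^\infty$, $\partial_xA_a\neq0$, and $\|D(A_a,B_a)\|\le\frac14$. Let $W_a\in C_c^\infty(Q_a)$ take values in square matrices of a fixed size.

A \emph{closed chain} of order $l$ consists of a word $a_1\dots a_l$ and points $(x_i,y_i)$, $i\in\ZZ/l\ZZ$, in the appropriate discs, with
\begin{equation}\label{chain}
x_{i-1}=A_{a_i}(x_i,y_{i-1}),\qquad y_i=B_{a_i}(x_i,y_{i-1}).
\end{equation}
This is the fixed point equation of a $\frac14$-Lipschitz map $\mathbf F$ on $\prod Q_{a_i}$, so each word has at most one closed chain. Let $\mathcal P$ be the derivative of $P_{a_l}\circ\dots\circ P_{a_1}$ at $(x_0,y_0)$. Eliminating variables in the linearization of \eqref{chain} gives
\[
|\det(I-\mathcal P)|\prod_i|\partial_xA_{a_i}|=|\det(I-D\mathbf F)|\ge(3/4)^{(d-1)l}.
\]
Hence the following sum over closed chains of order $l$ satisfies $|t_l|\le(C\sum_a\|W_a\|_\infty)^l$:
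\[
t_l=\sum\frac{\tr(W_{a_1}\cdots W_{a_l})}{|\det(I-\mathcal P)|\prod_i|\partial_xA_{a_i}|}.
\]

\begin{theorem}\label{crit}
Suppose that, for every $r$,
\[
\textup{(I)}\quad \sup_a\|(A_a,B_a)\|_{C^r}<\infty,\qquad
\textup{(II)}\quad \sum_a\|W_a\|_{C^r}<\infty .
\]
Then $D(z)=\exp(-\sum_{l\ge1}t_lz^l/l)$ is entire. Its bounds on compact sets depend only on the discs, the size of the matrices, and the bounds in \textup{(I)} and \textup{(II)}. If the weights depend holomorphically on a parameter and \textup{(II)} holds locally uniformly, then $D$ is holomorphic in that parameter too.
\end{theorem}

\begin{proof}
Embed each disc in a torus, and put $L_af=|\partial_xA_a|^{-1}W_a\,f\circ P_a$. For frequencies $k=(\xi,\eta)$ and $k'=(\xi',\eta')$, the Fourier matrix of $L_a$ is, up to normalization,
\[
M_a(k,k')=\int_{Q_a}W_a\,e^{i(\xi'x-\eta y-\xi A_a+\eta'B_a)}\,dx\,dy .
\]
We suppress the finite indices for discs and vector components. Write $M=\sum_aM_a=N+R$, where $N$ contains the entries with $|(\xi',\eta)|<\frac12|(\xi,\eta')|$. For the other entries the gradient of the phase has norm at least $c(|k|+|k'|)$. Integration by parts gives
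\begin{equation}\label{R}
|R(k,k')|\le C_r(1+|k|+|k'|)^{-r}\quad\text{for every }r.
\end{equation}

Put $q(k)=|\eta|^2-|\xi|^2$. If $N(k,k')\ne0$, then
\[
q(k')-q(k)\ge\tfrac35(|k|^2+|k'|^2)>0 .
\]
Along a path $k_0,\dots,k_l$ of nonzero entries of $N$, we therefore have $|k_i|\le C(|k_0|+|k_l|)$. Moreover, $|q|$ decreases by a factor of at least $4$ at each step while $q\le0$, and increases by such a factor once $q\ge0$. Thus
\begin{equation}\label{N}
N^l(k,k)=0\ \ (l\ge1),\qquad N^l(k,k')=0\ \text{ if } l>C\log(2+|k|+|k'|).
\end{equation}
By \eqref{R} and the bound on $|k_i|$, all finite products of $N$ and $R$, and their traces, are absolutely convergent sums. By dominated convergence they are limits of the corresponding expressions for finitely many $a$. Inserting a smooth frequency cutoff in the trace replaces the Dirac kernel of $L_{a_1}\cdots L_{a_l}$ by an approximate identity. Since the fixed points are nondegenerate, removing the cutoff gives $\sum_kM^l(k,k)=t_l$.

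Next, $|M^l(k,k')|\le C^l$. Indeed, consider \eqref{chain} for $1\le i\le l$ without the cyclic condition, and fix $y_0$. By contraction, $x_0\mapsto x_l$ is injective. Starting from $\delta y_0=0$, induction gives
\[
|\delta y_i|\le|\delta x_i|,\qquad |\partial_xA_{a_i}\,\delta x_i|\ge\tfrac34|\delta x_{i-1}|.
\]
Hence $\int\prod_i|\partial_xA_{a_i}|^{-1}dx_0\,dy_0\le C(4/3)^l$, and the claim follows from (II).

The entries of $R$ are summable, so expanding $N^l=(M-R)^l$ gives $|N^l(k,k')|\le C^l$ as well. By \eqref{N}, the entries of $(1-zN)^{-1}=\sum z^lN^l$ are polynomials in $z$, bounded by $(2+|k|+|k'|)^{C'}$ when $z$ ranges over a compact set. Put $G(z)=zR(1-zN)^{-1}$. After conjugation by the diagonal matrix $(1+|k|)^{C'+d}$, its entries are absolutely summable. It is then a holomorphic family of trace class operators on $\ell^2$, so $\det(1-G(z))$ has the required properties.

Finally, $1-zM=(1-G)(1-zN)$. Cyclicity of the trace gives, as power series,
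\begin{align*}
-z\frac d{dz}\log\det(1-G)&=\tr\big[(1-zM)^{-1}zR(1-zN)^{-1}\big]\\
&=\sum_{l\ge1}z^l\tr(M^l-N^l)=\sum_{l\ge1}t_lz^l .
\end{align*}
Thus $D=\det(1-G)$.
\end{proof}

\section{The meromorphic continuation}

We prove Theorem~\ref{A} by constructing maps and weights which satisfy Theorem~\ref{crit}. Section~\ref{branches} provides (I). Sections~\ref{small} and~\ref{decomp} provide (II).

\subsection{Hyperbolic branches}\label{branches}
In this subsection $X$ is $C^1$, $\Lambda$ is isolated and sectional-hyperbolic, and $\dim E^{cu}$ is arbitrary. The $E^s$-component of $X$ is bounded and invariant, hence zero. So $X\in E^{cu}$ on $\Lambda$.

At regular points let $N_z=X(z)^\perp$. Let $\psi_t$ be $D\varphi_t$ followed by orthogonal projection to $N$, and let $\psi_t^*=\frac{|X(z)|}{|X(\varphi_tz)|}\psi_t$. On $\Lambda$ we have $N=N^u\oplus N^s$, where $N^u=N\cap E^{cu}$ and $N^s$ is the projection of $E^s$. Let $u(z,t)$ be the conorm of $\psi^*_t|N^u_z$. Expansion of the area of $X\wedge v$, and domination, give $\lambda>0$ such that
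\begin{equation}\label{hyp}
u(z,t)\ge C^{-1}e^{\lambda t}\frac{|X(z)|^2}{|X(\varphi_tz)|^2},\qquad
\|\psi_t^*|N_z^s\|\le Ce^{-\lambda t}\min\{1,u(z,t)\}.
\end{equation}
Let $d^*$ be the distance associated with the norm $|v|/|X|$. Both $\log|X|$ and the maps $\varphi_t$, $|t|\le1$, are uniformly Lipschitz for $d^*$. Since the singularities are nondegenerate, every shell $\{e^{-R-1}\le|X|\le e^{-R}\}$ in $U$ is covered by $Cr^{-d}$ balls of $d^*$-radius $r\le1$.

Fix a large $\tau$. Divide a regular segment $(z,T)$ of $\Lambda$, with $T\ge\tau$, into $n$ equal steps of length in $[\tau,2\tau]$, with division points $z_0,\dots,z_n$. In the charts $v\mapsto\exp_{z_j}(|X(z_j)|v)$, the flow defines holonomy maps $P_j$ from a ball in $N_{z_j}$ to $N_{z_{j+1}}$, with $DP_j(0)=\psi^*_{T/n}$. In these charts $X$ has norm one at the origin and uniformly bounded derivatives. Hence the balls have uniform size, and the $P_j$ and their flight times have bounded, equicontinuous derivatives (compare \cite{GY}). If $X$ is $C^\infty$, their derivatives of every order are uniformly bounded.

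Write $u_j=u(z_j,T/n)$ and $b_j=\|DP_j(0)|N^s\|$. For $\tau$ large, \eqref{hyp} gives
\begin{equation}\label{step}
b_j\le\tfrac14\min\{1,u_j\},\qquad u_j\ge4|X(z_j)|^2/|X(z_{j+1})|^2 .
\end{equation}
For $\frac12\le\theta<1$, call the segment \emph{$(K,\theta)$-good} if
\[
(u_j\cdots u_{n-1})^{-1}\le K\theta^{2(n-j)}\qquad(0\le j\le n).
\]

An \emph{$\eta$-section} $\Sigma$ is a finite disjoint union of closed discs transverse to $X$, with coordinates $(x,y)$ in which, at points of $\Lambda$, the projections of $N^u$ and $N^s$ along $X$ are graphs of slope at most $\eta$ over the $x$- and $y$-spaces. Segments with both ends in the interior of $\Sigma$ form a $(d-1)$-manifold. The \emph{cross coordinates} of such a segment are the $x$-coordinate of its end and the $y$-coordinate of its start, together with the labels of the two discs.

A \emph{branch over a box $Q$} is an open set of segments which the cross coordinates map diffeomorphically onto $Q$. Its segments go from $(A(x,y),y)$ to $(x,B(x,y))$. Since $Q$ is connected, two branches over $Q$ are equal or disjoint.

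\begin{lemma}\label{tube}
For each $\theta$ there is $r_1>0$ with the following property. Given $K$, an $\eta$-section, and a compact subset $\Sigma_0$ of its interior, there are $T_0,r_0,r_2,C>0$ such that every $(K,\theta)$-good segment $(z,T)$ with ends in $\Sigma_0$ and $T\ge T_0$ lies in a branch over any box $Q$ of diameter at most $r_0$ containing its cross coordinates. Moreover:
\begin{enumerate}
\item $\|D(A,B)\|\le2\eta$, the length is $C$-Lipschitz on $Q$, and the segments of the branch correspond to orbits $v_{j+1}=P_jv_j$ with $|v_j|\le C\operatorname{diam}(Q)(\theta^j+\theta^{n-j})$.
\item If $X$ is $C^\infty$, all derivatives of $A$, $B$, the length, the $v_j$, and the times at which they are reached are bounded independently of the segment.
\item A segment with cross coordinates in $Q$ belongs to this branch if its ends and length are $r_2$-close to those of $(z,T)$ and it stays $r_1$-close to $(z,T)$ in $d^*$.
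\end{enumerate}
\end{lemma}

\begin{proof}
Put $m_j=\theta^{j-n}(u_j\cdots u_{n-1})^{-1}+\theta^{-j}b_0\cdots b_{j-1}$. By \eqref{step},
\begin{equation}\label{ratio}
b_j/\theta\le m_{j+1}/m_j\le\theta u_j .
\end{equation}
Also $m_j\le K\theta^{n-j}+\theta^j$ and $m_0,m_n\ge1$. Substitute $v_j=m_jw_j$. The maps $\tilde P_j(w)=P_j(m_jw)/m_{j+1}$ are still uniformly smooth. Their derivatives at $0$ contract $N^s$ by $\theta$ and expand $N^u$ by $1/\theta$. Summing geometric series shows that the derivative at $0$ of
\[
(w_j)\longmapsto\big((w_{j+1}-\tilde P_jw_j)_j,\ w_0^s,\ w_n^u\big)
\]
has an inverse of norm at most $C/(1-\theta)$ in the supremum norm, with $C$ independent of $K$ and $n$. The implicit function theorem gives orbits parametrized by $(v_0^s,v_n^u)$ in a ball of uniform size. The derivatives of $v_j$ are $O(m_j)$. Since $\sum m_j$ is bounded, so are the derivatives of the sums of flight times.

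At the reference segment, tangent vectors to this family satisfy $|\delta v_0^u|\le K\theta^n|\delta v_n^u|$ and $|\delta v_n^s|\le\theta^n|\delta v_0^s|$. Project both ends to $\Sigma$ along the flow. For large $T_0$, the cross coordinates are then coordinates of uniform size on the family, and $\|D(A,B)\|\le\frac32\eta$ at the reference segment. Equicontinuity gives (1), and (2) follows from the derivative bounds.

For (3), take the member of the family with the same $(v_0^s,v_n^u)$ as the given segment. The difference of the two orbits solves the linearized equation with zero boundary data, up to a perturbation of the coefficients which tends to zero with $r_1$. The ratios in \eqref{ratio} are bounded above and below independently of $K$. So the difference vanishes once $r_1$ is small in terms of $\theta$ alone.
\end{proof}

On a closed orbit, extend $u_j$ periodically and put
\begin{equation}\label{perweight}
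m_j=\sup_{k\ge j}\theta^{j-k}(u_j\cdots u_{k-1})^{-1}\ge1 .
\end{equation}
This is finite by \eqref{step}. Since $m_{j+1}/m_j=\min\{m_{j+1},\theta u_j\}$, it satisfies \eqref{ratio}. So the periodic linearized equation is also uniformly invertible after rescaling. Taking $\theta=\frac12$, the proof of (3) gives the following form of rescaled expansivity \cite{WW}.

\begin{lemma}\label{isol}
There is $r_3>0$ such that two closed orbits in $\Lambda$ of length at least $\tau$ coincide if their lengths differ by at most $r_3$ and they stay $r_3$-close in $d^*$ for a full turn.
\end{lemma}

Every closed orbit leaves a fixed neighborhood of the singularities. Hence there are at most $Ce^{CT}$ closed orbits of length at most $T$, and $\zeta_\phi$ converges for large $\re s$.

\subsection{Orbit segments with small entropy}\label{small}
Until the end of Section~\ref{natural}, $X$ is $C^\infty$ and $\dim E^{cu}=2$. Then $u(z,t)$ is multiplicative in time, and is comparable to $\|\psi^*_t\|$ by \eqref{hyp}. Fix a small $\vep\in(0,\lambda/4)$. A segment $(z,T)$ is \emph{slow} if $u(z,t)\le e^{2\vep t}$ for $0\le t\le T$.

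Let $\sigma\in\Lambda$ be a singularity. If $E^{cu}_\sigma$ is expanded, then $|X|$ decreases exponentially along backward orbits of $\Lambda$ near $\sigma$, so no periodic orbit comes close to $\sigma$. Otherwise the eigenvalues on $E^{cu}_\sigma$ are $-\lambda_c<0<\lambda_u$, with $\lambda_c<\lambda_u$, and the others have real part less than $-\lambda_c$.

Choose an open neighborhood $V$ of the singularities which contains no periodic orbit and is so small that the following hold. If an orbit of $\Lambda$ stays in the component of $V$ around a singularity of the second kind during $[0,\ell]$, its velocity satisfies
\begin{equation}\label{speed}
|X(t)|\ge C^{-1}\max\big\{e^{-(\lambda_c+\vep)t}|X(0)|,\ e^{-(\lambda_u+\vep)(\ell-t)}|X(\ell)|\big\}.
\end{equation}
This follows from $X\in E^{cu}$ and the continuity of $E^{cu}$. The difference $\Delta(t)$ of two orbits in that component, in coordinates, solves a linear equation with coefficients close to $DX(\sigma)$. Persistence of exponential dichotomies gives
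\begin{equation}\label{diff}
|\Delta(t)|\le C\big(e^{-(\lambda_c-\vep)t}|\Delta(0)|+e^{-(\lambda_u-\vep)(\ell-t)}|\Delta(\ell)|\big).
\end{equation}

Call a segment \emph{simple} if it is slow, lies in $V$, or has length at most one.

\begin{lemma}\label{cover}
There is $c_0$, depending only on $d$, such that for every $r>0$ there is $C_*=C_*(\vep,V,r)$ with the following property. Consider the periodic points $z\in\Lambda$ with $|X(z)|\ge e^{-R}$, $R\ge0$, for which $(z,T)$ can be cut into at most $m$ simple pieces. They are covered by $(1+R)C_*^{m}e^{c_0\vep T}$ sets of diameter at most $r$ for the distance $\max_{0\le t\le T}d^*(\varphi_t\cdot,\varphi_t\cdot)$.
\end{lemma}

\begin{proof}
There are at most $3^m\binom{\lfloor T\rfloor+m}{m}\le C^me^{\vep T}$ choices for the types of the pieces and the integer parts of the cut times. Fix one choice. We can make the cut times common to all segments by inserting pieces of bounded length and allowing a constant factor in the definition of slow.

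Cover the initial points by $C(1+R)$ sets of diameter $r$, and refine the cover piece by piece. It suffices to show that a piece of length $\ell$ multiplies the number of sets by at most $Ce^{5d\vep\ell}$. This is clear for pieces of bounded length.

On a slow piece, use the maximum norm on $N^u\oplus N^s$. Then $|P_jv|\le e^{\vep\tau}u_j|v|$ for small $v$, and the accumulated time shift is $O(\sum|v_j|)$. It is thus enough to specify the initial point with precision $ce^{-3\vep\ell}$.

On a piece in $V$, \eqref{speed} and \eqref{diff} give
\[
\frac{|\Delta(t)|}{|X(t)|}\le Ce^{2\vep\ell}\Big(\frac{|\Delta(0)|}{|X(0)|}+\frac{|\Delta(\ell)|}{|X(\ell)|}\Big).
\]
It is thus enough to specify both ends with precision $ce^{-2\vep\ell}$. The final points lie in $O(1+\ell)$ shells, so there are at most $C(1+\ell)e^{4d\vep\ell}$ choices.
\end{proof}

\subsection{The random decomposition}\label{decomp}
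Choose a $\frac1{10}$-section $\Sigma$ and a smooth $\rho:\Sigma\to[0,1]$, supported in its interior, such that every point of $\Lambda\setminus V$ reaches the interior of $\{\rho=1\}$ at a time in $(0,1)$. To obtain $\Sigma$, take finitely many small adapted discs, subdivide them, and move the pieces slightly along the flow to make them disjoint, as in \cite{BW}. Transporting the coordinates by the flow preserves slopes.

Fix a smooth $\chi:\RR\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\theta=e^{-\vep\tau/2}$, and let $K$ be a large constant, chosen below.

A \emph{crossing} of the orbit of $z$ is a time $t$ with $\varphi_tz\in\{\rho>0\}$. For $t<t'$ put
\[
H(t,t')=\int_t^{t'}e^{\vep(t'-v)}\,\|\psi^*_{t'-v}(\varphi_vz)\|^{-1}\,dv .
\]
We use the Hilbert--Schmidt norm, so that $H$ is smooth. Make the following independent random choices:
\begin{itemize}
\item each crossing $t$ is \emph{active} with probability $\rho(\varphi_tz)$;
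\item each pair of crossings $t<t'$ is \emph{linked} with probability $\chi(H(t,t')/K)$.
\end{itemize}
An active crossing $t_*$ is a \emph{mark} if every active crossing $t<t_*$ is linked to some active crossing in $(t,t_*]$.

On a segment $(z,T)$ with ends in $\Sigma$, use only times in $[0,T]$ and declare $0$ to be an active crossing. Let $p_k(z,T)$ be the probability that $T$ is a mark and that $(0,T]$ contains exactly $k$ marks. On a closed orbit $\gamma$, use all real times and make the choices $T_\gamma$-periodically. Let $n_\gamma$ be the number of marks modulo $T_\gamma$.

The marks have an exact renewal property. Let $t_1<\dots<t_l<t_{l+1}=t_1+T_\gamma$ be crossings of $\gamma$. The probability that all the $t_i$ are marks, with exactly $k_i$ marks in $(t_i,t_{i+1}]$, is
\begin{equation}\label{renew}
\prod_{i=1}^lp_{k_i}(\varphi_{t_i}z,\ t_{i+1}-t_i).
\end{equation}
Indeed, all the $t_i$ are marks exactly when they are active and each active $t\in[t_i,t_{i+1})$ is linked to an active crossing in $(t,t_{i+1}]$. In that case, crossings before $t_i$ impose no condition on later marks. The events for the $l$ segments involve disjoint sets of random choices.

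\begin{lemma}\label{marks}
There is $L=L(K)$, tending to infinity with $K$, such that the following hold for a segment $(z,T)$ of $\Lambda$ with ends in $\supp\rho$ and $p_k(z,T)>0$.
\begin{enumerate}
\item If $T\ge\tau$, it is $(CK,\theta)$-good.
\item It can be cut into at most $3(k+1+T/L)$ simple pieces. The same holds, for a suitable base point, for a closed orbit of length $T$ with $\mathbb P(n_\gamma<k)>0$.
\item If $T\ge T_0$ and $r_0$ is small, then $\|p_k\|_{C^r}\le C_rT^{3r}$ on the branch given by Lemma~\ref{tube}, with $C_r$ independent of $k$ and of the segment.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a configuration of positive probability in the event in question.

(1) Following links gives active crossings $0=t_0<\dots<t_q=T$ with $H(t_i,t_{i+1})\le2K$. Gaps between crossings are bounded below, and the logarithm of the integrand of $H$ is uniformly Lipschitz. Thus, for $v\in[t_i,t_{i+1}]$,
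\[
u(\varphi_vz,t_{i+1}-v)^{-1}\le CKe^{-\vep(t_{i+1}-v)} .
\]
The speed is bounded below on $\Sigma$, so \eqref{hyp} gives $u(\varphi_{t_{i+1}}z,T-t_{i+1})\ge C^{-1}e^{\lambda(T-t_{i+1})}$. Multiplying proves (1).

(2) We cut backwards, starting at $v=T$. Let $t'$ be the last active crossing strictly before $v$. Crossings with $\rho=1$ are active, so the orbit lies in $V$ during $[t',v-1]$. Hence $[t',v]$ consists of at most two simple pieces. If $t'$ is a mark, restart from $v=t'$.

Otherwise some active $t<t'$ is not linked to $t'$, so $H(t,t')>K$. Let $v'\in[t,t']$ maximize
\[
f(w)=e^{2\vep(t'-w)}/u(\varphi_wz,t'-w).
\]
Maximality implies that $[v',t']$ is slow. Also $K<H(t,t')\le f(v')/\vep$, while $f(v')\le Ce^{C(t'-v')}$. Hence $t'-v'\ge L:=C^{-1}\log(\vep K/C)$. Restart from $v=v'$, and stop on reaching $0$. Each round creates at most three pieces, and every round before the last uses a mark or a time interval of length $L$.

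On a closed orbit, run the same procedure until it has covered a time at least $T$. Keep the first $T$ units of the interval covered. This works because an initial part of a simple piece is simple.

(3) For small $r_0$, all crossings along the branch are continuations of the $O(T)$ intersections of $(z,T)$ with a fixed neighborhood of $\supp\rho$ in $\Sigma$. The function $p_k$ is a polynomial in the $O(T^2)$ probabilities $\rho$ and $\chi(H/K)$. It is affine in each variable and takes values in $[0,1]$ on the unit cube. Its partial derivatives of order $r$ are therefore bounded by $2^r$.

By Lemma~\ref{tube}(2), it remains to show that $|\partial^rH|\le C_rT^rH$. Along the branch, $\psi^*$ is a product of $O(T)$ matrices $DP_j(v_j)$ and two uniformly invertible end factors. All factors have bounded derivatives. By \eqref{step}, the $DP_j(v_j)$ map the cone $\{|v^s|\le|v^u|\}$ into $\{|v^s|\le\frac12|v^u|\}$. As $N^u$ is a line, the norm of any consecutive product is comparable to the expansion of any vector in the smaller cone. So norms of consecutive products are multiplicative up to a bounded factor. Leibniz's rule now gives $\|\partial^r\psi^*\|\le C_rT^r\|\psi^*\|$. The same relative bound follows for the integrand of $H$, and then for $H$.
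\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Take $C_*$ from Lemma~\ref{cover} with $r=\min\{r_1,r_3\}$. It does not depend on $K$, because $r_1$ does not. Fix $K$ so large that $C_*^{3/L}\le e^{\vep}$. Then take $T_0,r_0,r_2$ from Lemma~\ref{tube}, with $r_0$ so small that the branches stay in $U$. Choose $k_0$ such that every segment with $k_0$ crossings has length at least $T_0$. Define $\omega_k$ by
\begin{equation}\label{omega}
1-\sum_{k\ge k_0}\omega_kz^k=(1-z)\exp\sum_{1\le k<k_0}\frac{z^k}k=\exp\Big(-\sum_{k\ge k_0}\frac{z^k}k\Big).
\end{equation}
This function is entire, so $|\omega_k|^{1/k}\to0$.

Choose finitely many boxes $Q_i$ of diameter at most $r_0$, and $g_i\in C_c^\infty(Q_i)$ whose sum is one on the cross coordinates of all segments with ends in $\supp\rho$. Our indices $a$ are the triples consisting of an integer $k\ge k_0$, an index $i$, and a branch over $Q_i$ which contains a segment of a periodic orbit of $\Lambda$ with ends in $\supp\rho$ and $p_k>0$. On this branch put
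\[
w_a=\omega_k\,g_i\,p_k\,e^{\int\phi\,dt-sT},\qquad
W_a^{(j)}=w_a\,\partial_xA_a\,\big({\textstyle\bigwedge^j}DP_a\big)^{\mathsf T}\quad(0\le j\le d-1),
\]
where $T$ is the length of the segment.

\emph{The hypotheses of Theorem~\ref{crit}.} Condition (I) is Lemma~\ref{tube}(2). We have
\[
DP_a=\begin{pmatrix}0&0\\0&\partial_yB_a\end{pmatrix}+\frac1{\partial_xA_a}\begin{pmatrix}1\\ \partial_xB_a\end{pmatrix}\begin{pmatrix}1&-\partial_yA_a\end{pmatrix}.
\]
The second term has rank one. So $\partial_xA_a\bigwedge^jDP_a$ is a polynomial in the entries of $D(A_a,B_a)$, and has bounded derivatives. Also $\int_0^T\phi\,dt\le(\beta(\phi)+\vep)T+C$. Hence, locally uniformly in $s$,
\[
\|W^{(j)}_a\|_{C^r}\le C_r|\omega_k|\,T^{3r}e^{(\beta(\phi)+\vep-\re s)T}.
\]
To count the indices with given $k$ and length at most $T$, choose a defining segment in each branch. Sort these segments by box, and by ends and length up to $r_2$. This gives $O(T)$ groups. By Lemmas~\ref{marks}(2), \ref{cover} and~\ref{tube}(3), there are at most $C^kTe^{(c_0+1)\vep T}$ indices. Thus (II) holds locally uniformly on
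\[
\re s>\beta(\phi)+c_1\vep,\qquad c_1=c_0+2.
\]
Let $D_j(s)$ be the value at $z=1$ of the determinant with weights $W_a^{(j)}$. It is holomorphic on this half-plane.

\emph{Identification of the determinants.} Take $\re s$ large, so that all the following series converge absolutely. A closed chain is a closed orbit in $U$, hence in $\Lambda$. Its unstable direction has slope at most $\frac18$ at each junction. By \eqref{chain}, its unstable multiplier has the sign of $\prod\partial_xA_{a_i}$, and $\det(I-\mathcal P)$ has the opposite sign. Since $\sum_j(-1)^j\tr\bigwedge^j\mathcal P=\det(I-\mathcal P)$, we obtain
\begin{equation}\label{super}
\sum_j(-1)^j\log D_j(s)=\sum_{l\ge1}\frac1l\sum_{\text{closed chains of order }l}w_{a_1}\cdots w_{a_l}.
\end{equation}

Collect the chains which run along a given closed orbit $\gamma$. The $g_i$ sum to one, since a segment lies in at most one branch over each box. The junctions of a chain form a tuple $t_1<\dots<t_l<t_1+T_\gamma$, with $t_1$ taken modulo $T_\gamma$. Each chain corresponds to $j_\gamma$ such tuples. By \eqref{renew}, the contribution of $\gamma$ is $j_\gamma^{-1}e^{\int_\gamma\phi-sT_\gamma}$ times
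\[
\mathbb E\Big[n_\gamma\sum_{l\ge1}\frac1l\sum_{k_1+\dots+k_l=n_\gamma}\omega_{k_1}\cdots\omega_{k_l}\Big]=\mathbb P(n_\gamma\ge k_0).
\]
The factor $n_\gamma$ counts the choices of the first mark, and the equality follows by taking logarithms in \eqref{omega}. Therefore
\begin{equation}\label{formula}
\zeta_\phi(s)=e^{E(s)}\prod_{j=0}^{d-1}D_j(s)^{(-1)^j},\qquad
E(s)=\sum_\gamma\frac{\mathbb P(n_\gamma<k_0)}{j_\gamma}\,e^{\int_\gamma\phi-sT_\gamma}.
\end{equation}
By Lemmas~\ref{marks}(2), \ref{cover} and~\ref{isol}, at most $CT^2e^{(c_0+1)\vep T}$ closed orbits of length at most $T$ contribute to $E$. Here we used $|X|\ge C^{-1}e^{-CT}$ along such an orbit. So $E$ is holomorphic on $\re s>\beta(\phi)+c_1\vep$ too. Since $c_1$ depends only on $d$ and $\vep$ is arbitrary, Theorem~\ref{A} follows. \qed

\medskip
We will need a uniform version for $\phi=0$. A \emph{cutoff at time $T'$} is a function $\mathcal W$ of segments with ends in $\Sigma$ which takes values in $[0,1]$, is multiplicative under concatenation, equals one on segments shorter than $T'$, and has $C^r$ norm at most $C_rT^r$ on the above branches of length $T$. Put
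\[
\zeta^{\mathcal W}(s)=\exp\sum_\gamma j_\gamma^{-1}\mathcal W(\gamma)e^{-sT_\gamma}.
\]

\begin{proposition}\label{unif}
Let $\vep'=2c_1\vep$. On $\re s>\vep'$ we can write $\zeta=F/G$ and $\zeta^{\mathcal W}=F^{\mathcal W}/G^{\mathcal W}$, where the four functions are holomorphic and tend to $1$ as $\re s\to\infty$. On compact sets they are bounded and satisfy
\[
|F-F^{\mathcal W}|+|G-G^{\mathcal W}|\le Ce^{-(\re s-\vep')T'} .
\]
These statements are uniform in $T'$, for fixed constants $C_r$, and over any $C^\infty$-bounded set of vector fields sufficiently $C^1$-close to $X$.
\end{proposition}

\begin{proof}
The maximal invariant set in $U$ varies upper semicontinuously, and its splitting varies continuously. So $V$, $\Sigma$, $\rho$ and all the constants above can be chosen uniformly, with $\Sigma$ a $\frac18$-section. Multiplying $w_a$ and the terms of $E$ by $\mathcal W$ gives \eqref{formula} for $\zeta^{\mathcal W}$. Take $F,G$ to be the numerator and denominator in \eqref{formula}.

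For the comparison, fix $s$ and multiply instead by $1+\xi(\mathcal W-1)$, with $|\xi|\le2e^{(\re s-\vep')T'}$. Only terms of length at least $T'-O(1)$ change. So the bounds for (II) and $E$ hold with $\re s$ replaced by $\vep'$. The resulting functions are bounded and holomorphic in $\xi$. Schwarz's lemma compares their values at $\xi=0$ and $\xi=1$.
\end{proof}

\section{The natural boundary}\label{natural}

The idea is to measure how regularly $\zeta(s)$ depends on the vector field at a homoclinic bifurcation. Continuation across the imaginary axis would force more regularity than the newly created periodic orbit allows.

For a disc $\mathbb D$ centered on the imaginary axis and $n\ge1$, let $\mathcal C(\mathbb D,n)\subset\mathcal U$ consist of the vector fields whose zeta function extends holomorphically to $\mathbb D$ with $|\zeta|\le n$. Every vector field for which Theorem~\ref{B} fails belongs to one of countably many such sets.

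Each $\mathcal C(\mathbb D,n)$ is closed in $\mathcal U$. Indeed, if $X_i\to X$, the zeta functions converge for large $\re s$, since closed orbits are hyperbolic and their number has a uniform exponential bound. Now apply Montel's theorem to the extensions on $\mathbb D$ and to the functions $F,G$ of Proposition~\ref{unif}, with $\vep'$ smaller than the radius of $\mathbb D$.

By Baire's theorem, it remains to show that $\mathcal C(\mathbb D,n)$ has empty interior. Suppose not, and choose $X_0$ in its interior with a homoclinic loop.

\subsection{Unfolding the loop}
Let $X_\alpha=X_0+\alpha Y$ split the loop with nonzero speed. Take $Y$ supported near a regular point of the loop, and vanishing near the second loop if there is one. Write $\zeta_{[\alpha]}$ for the zeta function of $X_\alpha$. Fix $s_0$ such that, for small $\alpha$, there are at most $Ce^{s_0T}$ closed orbits of length at most $T$.

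The dominated splitting, with $X_0\in E^{cu}$, excludes both an orbit flip and an inclination flip along a loop. Since $\lambda_c<\lambda_u$, Shilnikov's theorem \cite{Sh} (see also \cite{HS}) applies. After a choice of sign it says the following. A periodic orbit going once around the unfolded loop exists exactly when $\alpha>0$, and its period is $(1+o(1))\lambda_c^{-1}\log(1/\alpha)$. There is no such orbit near an unbroken loop.

Fix small $\vep,\eta>0$ and a large integer $N$. Given a large $T$, put
\[
\delta=e^{-\lambda_cT},\qquad T'=(1-\eta)T .
\]
In adapted coordinates which straighten the local invariant manifolds of $\sigma$, take a small box $V_1=\{|z^s|,|z^u|\le r\}$ disjoint from $\Sigma$ and $\supp Y$. A \emph{passage} is a maximal time interval spent in $V_1$. Long passages enter and leave transversally. So $\mathcal W=\prod_i\chi(\ell_i-T')$, where the $\ell_i$ are the lengths of the passages of a segment, is a cutoff at time $T'$.

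\begin{lemma}\label{head}
For $|\alpha|\le N\delta$, locally uniformly on $\re s>s_0$,
\[
|\partial_\alpha^N\zeta^{\mathcal W}_{[\alpha]}(s)|\le C_Ne^{N\lambda_c(1-\eta/2)T}.
\]
\end{lemma}

\begin{proof}
Consider a closed orbit whose passages have length at most $T'+2$. Apply \eqref{speed} and \eqref{diff} in arbitrarily small neighborhoods of $\sigma$. On a passage $[0,\ell]$ they give
\[
|X(t)|=e^{o(T)}\big(e^{-\lambda_ct}+e^{-\lambda_u(\ell-t)}\big).
\]
In particular $|X(t)|^2\ge e^{-\lambda_ct-\lambda_u(\ell-t)-o(T)}$. Between times $t\le t'$ of the passage, area in $E^{cu}$ is multiplied by $J=e^{(\lambda_u-\lambda_c)(t'-t)+o(T)}$. Hence
\[
\frac1{u(\varphi_tz,t'-t)}=\frac{|X(t')|^2}{J\,|X(t)|^2}\le e^{o(T)}\big(1+e^{\lambda_ct'-\lambda_u(\ell-t')}\big)\le e^{\lambda_cT'+o(T)} .
\]
Starting outside the interior of $V_1$, we have $u\ge C^{-1}e^{\lambda t}$ by \eqref{hyp}. So, if we use \eqref{perweight} with $\theta$ sufficiently close to one,
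\[
m_*:=\max_jm_j\le Ce^{\lambda_c(1-\eta/2)T}.
\]
Substitute $v_j=m_jw_j/m_*$, and measure the increment of $\alpha$ in units of $1/m_*$. As $1\le m_j\le m_*$, the rescaled maps are uniformly smooth in both variables. By \eqref{ratio}, the periodic linearized equation is uniformly invertible. The implicit function theorem bounds the $k$-th $\alpha$-derivatives of $T_\gamma$ and of the long passage times by $C_kT_\gamma m_*^k$. Differentiating the series for $\log\zeta^{\mathcal W}_{[\alpha]}$ term by term proves the lemma.
\end{proof}

\begin{lemma}\label{loop}
There is $c>0$, independent of $\vep,\eta,N$, such that for $\eta<c$ the following hold along a sequence $T\to\infty$.
\begin{enumerate}
\item For $-N\delta\le\alpha\le0$, every closed orbit with $\mathcal W\ne1$ has length greater than $(1+c)T$.
\item For $\alpha=\delta$, there is a periodic orbit with $\mathcal W=0$ and period $T+o(T)$.
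\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is Shilnikov's theorem. For (1), consider a closed orbit of length at most $(1+c)T$ with a passage longer than $T'$. It leaves this passage within $e^{-\lambda_cT'+o(T)}$ of one of the two unstable separatrices. It returns to the start of the passage after a time $t\le2cT$. If $c$ is small in terms of the Lipschitz constant of $X_0$ and the eigenvalues, Gronwall's inequality keeps it within $e^{-\lambda_cT/2}$ of that separatrix of $X_0$ until time $t$.

At time $t$ the separatrix is then within $Ce^{-\lambda_cT/2}$ of $W^s_{loc}(\sigma)\cap V_1$. For small $c$, any orbit this close to $W^s_{loc}(\sigma)\cap V_1$ at time $t$ stays in $V_1$ during $[t+1,t+4cT]$.

At most one separatrix is not homoclinic. If there is one, it lies outside $V_1$ at arbitrarily large times. Choose $T$ so that this happens at time $3cT$. This excludes that separatrix.

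So the closed orbit follows a homoclinic loop. When the loop enters $V_1$ for good, the closed orbit begins a passage longer than $3cT$, which must be the original one. It therefore goes once around the loop. This is impossible for $\alpha\le0$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}
Fix a real $s_1$ with $(s_1-s_0)(1+c)>s_1$. Let $\mathbb D$ have center $iy_0$ and radius $\varrho\le1$, and put
\[
\Omega=\mathbb D\cup\{\varrho/2<\re s<s_1+1,\ |\operatorname{Im}s|<|y_0|+1\}.
\]
Neither $s_1$ nor $\Omega$ depends on $\vep,\eta,N$. Assume $\vep'<\varrho/4$. Consider the finite difference
\[
f_T=\sum_{i=0}^N(-1)^i\binom Ni\zeta_{[(1-i)\delta]},
\]
and let $f_T^{\mathcal W}$ be the same expression with the cutoff. Pass to a subsequence in Lemma~\ref{loop} along which the denominators in Proposition~\ref{unif} converge. Their limits are not identically zero. Hence $f_T$ and $f_T^{\mathcal W}$ are eventually locally bounded on $\re s>\vep'$, outside a discrete subset of $\{\re s\le s_0\}$. By assumption, $f_T$ is also bounded on $\mathbb D$.

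Let $v$ and $v^{\mathcal W}$ be the upper semicontinuous regularizations of $\limsup T^{-1}\log|f_T|$ and $\limsup T^{-1}\log|f_T^{\mathcal W}|$. They are nonpositive and subharmonic (possibly identically $-\infty$), and so extend across the discrete set; see \cite[Chapter 3]{Ra}. Thus $v$ is subharmonic on $\Omega$, and $v^{\mathcal W}$ on $\re s>\vep'$.

By Lemma~\ref{head}, $v^{\mathcal W}\le-N\lambda_c\eta/2$ on $\re s>s_0$. The two-constants theorem gives $v^{\mathcal W}\le-c'N$ on $\Omega\cap\{\re s\ge2\vep'\}$, with $c'>0$ independent of $N$. Choose $N$ with $c'N>s_1+1$. Proposition~\ref{unif} now gives $v(s)\le-(1-\eta)(\re s-\vep')$ on $\Omega\cap\{\re s>2\vep'\}$. Since $v\le0$ everywhere, the subharmonic function $v+\re s$ satisfies
\begin{align*}
v(s)+\re s&\le2\vep'+\eta(s_1+1)&&\text{on }\Omega,\\
v(s)+\re s&\le-\varrho/2&&\text{on }\mathbb D\cap\{\re s<-\varrho/2\}.
\end{align*}
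The domain $\Omega$ is fixed. If $\vep$ and $\eta$ were chosen small enough, the two-constants theorem gives $v(s_1)<-s_1$.

On the other hand, Lemma~\ref{loop} shows that $(\zeta_{[\alpha]}-\zeta_{[\alpha]}^{\mathcal W})(s_1)$ is at least $e^{-s_1T-o(T)}$ for $\alpha=\delta$. For the other $N$ values of $\alpha$ it is $O(e^{-(s_1-s_0)(1+c)T})$. Also $v^{\mathcal W}(s_1)<-s_1$. Hence $|f_T(s_1)|\ge e^{-s_1T-o(T)}$, that is, $v(s_1)\ge-s_1$. This contradiction proves Theorem~\ref{B}. \qed

\section{The prime orbit theorem}

Let $\Lambda$ be as in Theorem~\ref{C}. From the previous sections we use only Section~\ref{branches}.

The strong stable leaves form a continuous foliation near $\Lambda$ \cite{AM}, and $W^s(\gamma_*)$ is a union of leaves. Projecting along them shows that $W^s(\gamma_*)$ meets the unstable manifold of each periodic orbit of $\Lambda$ in a dense set. These intersections are transverse. Together with (H), this shows that all periodic orbits of $\Lambda$ are homoclinically related. Moreover $h>0$ \cite[Theorem C]{PYY21}, and a Lorenz attractor is a multi-singular hyperbolic chain recurrence class. These are the hypotheses of the following result.

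\begin{theorem}[{\cite[Theorem B]{PYYZ}}]\label{window}
There are $\Delta,C>0$ such that, for large $T$, the number of periodic orbits in $\Lambda$ with period in $(T-\Delta,T]$ lies between $C^{-1}e^{hT}/T$ and $Ce^{hT}/T$. The average of their normalized orbit measures $\mu_\gamma$ converges to the unique measure of maximal entropy $\mu$.
\end{theorem}

The measure $\mu$ is ergodic and gives no mass to the singularities. Since it is extremal, the proportion of these orbits with $\mu_\gamma$ outside any given neighborhood of $\mu$ tends to zero.

Summing over periodic orbits, define a measure on $(0,\infty)$ by
\[
\mathsf a=\sum_\gamma T_\gamma e^{-hT_\gamma}\delta_{T_\gamma}.
\]
Its mass on $(T-\Delta,T]$ lies between two positive constants for large $T$. The number of periodic orbits of period at most $T$ is $\int_0^Tt^{-1}e^{ht}\,d\mathsf a(t)$. So Theorem~\ref{C} follows once we prove
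\begin{equation}\label{goal}
\int f(t-T)\,d\mathsf a(t)\longrightarrow\int f\,dt\qquad\text{for all }f\in C_c(\RR).
\end{equation}

\subsection{Splitting and joining closed orbits}

\begin{proposition}\label{conv}
For $f\in C_c(\RR)$, we have $\int f(t-T)\,d(\mathsf a*\mathsf a-t\,\mathsf a)(t)=o(T)$.
\end{proposition}

\begin{proof}
\emph{Good points.} Put $\kappa=(\log2)/(4\tau)$ and, for $K\ge1$,
\[
G_K=\{z\in\Lambda:\ |X(\varphi_{-t}z)|\ge K^{-1}e^{-\kappa t}\text{ for all }t\ge0\}.
\]
By \eqref{step}, every segment ending in $G_K$ is $(CK^2,2^{-1/2})$-good. If $|X(\varphi_{-t}z)|<e^{-\kappa t}$, then $|X|\le e^{-\kappa t/2}$ on a fixed proportion of the time interval $[-t,0]$. The maximal ergodic inequality therefore gives, for every invariant probability $\nu$,
\begin{equation}\label{max}
\nu\{z:|X(\varphi_{-t}z)|<e^{-\kappa t}\text{ for some }t\ge L\}\le C\nu\{|X|\le e^{-\kappa L/2}\}.
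\end{equation}
In particular $\mu(\bigcup G_K)=1$. Fix $K$ and a transverse disc $\Sigma$ with $\mu_\Sigma(G_K)>0$, where $\mu_\Sigma$ is the measure induced by $\mu$ on $\Sigma$.

\emph{A small box.} Choose a Besicovitch density point $z_0$ of $G_K$ for $\mu_\Sigma$ at which small balls of radius $r$ have measure at least $r^d$. Almost every point of $G_K\cap\Sigma$ qualifies. Take coordinates centered at $z_0$ and adapted to the splitting there, and write $Q(r)=\{|x|<r,|y|<r\}$.

Fix $\eta>0$. The polynomial lower bound gives arbitrarily small $r$ with $\mu_\Sigma(Q(4r))\le C\mu_\Sigma(Q(r))$. Pigeonholing the radius in $[r,2r]$ and using the density property, we find $\eta'>0$ and arbitrarily small $r$ such that $Q=Q(r)$ and $Q'=Q((1+\eta')r)$ satisfy
\[
\mu_\Sigma(\overline{Q'})\le(1+\eta)\,q,\qquad q:=\mu_\Sigma(Q\cap G_K)>0 .
\]
If $\mu_\gamma$ is close enough to $\mu$, then $\gamma$ visits $Q'$ at most $(1+2\eta)qT_\gamma$ times and visits $Q\cap G_{2K}$ at least $(1-\eta)qT_\gamma$ times. For the second assertion, use weak convergence on the open set of points in $Q$ which satisfy the strict inequality defining $G_{2K}$ for $t\le L$. Then use \eqref{max}, with $L$ large, to discard the visits where it fails for some $t>L$. Call these periodic orbits \emph{typical}.

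\emph{Words.} Near $z_0$ the slopes of the splitting are arbitrarily small. Lemma~\ref{tube} therefore gives $T_0$ such that, for small $r$, every segment of $\Lambda$ from $Q$ to $Q\cap G_{4K}$ of length at least $T_0$ lies in a branch over $Q'$ whose map $(A,B)$ contracts $Q'$ into a compact subset of $Q'$.

Let $\mathcal A$ be the set of these branches. For $a\in\mathcal A$, let $T_a$ be the length of one of its segments. By \eqref{chain}, each word $a_1\dots a_l$ determines exactly one closed orbit in $\Lambda$ with $l$ distinguished visits to $Q'$. Its length is $\sum T_{a_i}+O(lr)$. Different words give different marked orbits, because the branches are disjoint. Conversely, every closed orbit with $l$ distinguished visits to $Q\cap G_{4K}$, separated by times at least $T_0$, comes from a word.

Put $\mathsf b=\sum_{a\in\mathcal A}e^{-hT_a}\delta_{T_a}$. A long typical orbit comes from $(1+O(\eta))qT_\gamma$ words of length one, and from $(1+O(\eta))q^2T_\gamma^2$ words of length two. Any closed orbit comes from $O(T_\gamma^l)$ words of length $l$. By Theorem~\ref{window}, the atypical and multiply traversed orbits thus contribute a mass $o(1)$ to $\mathsf b$, and $o(T)$ to $\mathsf b*\mathsf b$, on $[T,T+1]$. Apart from errors of these sizes,
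\[
\mathsf b=q\,\mathsf a\qquad\text{and}\qquad \mathsf b*\mathsf b=q^2\,t\,\mathsf a
\]
hold up to moving atoms by $O(r)$ and multiplying masses by $1+O(\eta)+O(r)$. The factor $q^2$ cancels. Since $\mathsf a$ has bounded mass on unit intervals, the proposition follows on letting $T\to\infty$, then $r\to0$, then $\eta\to0$.
\end{proof}

\subsection{The periods are not arithmetic}
Unbounded passage times near a singularity are also the source of mixing in \cite{LMP}.

\begin{lemma}\label{lattice}
There is no $c>0$ such that all periods in $\Lambda$ belong to $c\ZZ$.
\end{lemma}

\begin{proof}
Suppose there is. Asymptotic phase defines functions $\vartheta^s$ on $W^s(\gamma_*)$ and $\vartheta^u$ on $W^u(\gamma_*)$, with values in $\RR/c\ZZ$. They agree at homoclinic points, because their difference is, up to sign, the limit modulo $c$ of the periods of orbits shadowing the homoclinic orbit.

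By (H), each regular point of $\Lambda$ has a neighborhood with a continuous open projection $\pi$ to $W^u(\gamma_*)$ along strong stable leaves. In this neighborhood $W^s(\gamma_*)$ is dense, and $\vartheta^s=\vartheta^s\circ\pi=\vartheta^u\circ\pi$ on it. So $\vartheta^s$ extends to a continuous function $\vartheta$ on a neighborhood of the regular part of $\Lambda$. It satisfies $\vartheta(\varphi_ty)=\vartheta(y)+t$ whenever both sides are defined.

Let $\sigma\in\Lambda$ be a singularity. Transitivity gives a regular point $z\in\Lambda\cap W^s(\sigma)$. Take a regular point $w\in W^u(\sigma)\subset\Lambda$. By the inclination lemma there are points $z_t$, for all large real $t$, with $z_t\to z$ and $\varphi_tz_t\to w$. Then $t$ converges modulo $c$ as $t\to\infty$, which is absurd.
\end{proof}

Let $\mathcal L(s)=\int e^{-st}\,d\mathsf a(t)$ for $\re s>0$, and put
\[
g(v,\xi)=\delta\,\mathcal L(\delta+i\xi),\qquad \delta=e^{-v}.
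\]
Apply Proposition~\ref{conv} with a partition of unity into unit intervals. It gives $\mathcal L^2+\mathcal L'=o(\delta^{-2})$ at $\delta+i\xi$, uniformly for bounded $\xi$. Equivalently,
\begin{equation}\label{ode}
\partial_vg=g^2-g+o(1)\qquad(v\to\infty).
\end{equation}
The solutions of $g'=g^2-g$ are $0$ and $(1-Ce^v)^{-1}$. By Theorem~\ref{window}, $g(v,0)$ eventually stays in a compact subset of $(0,\infty)$. The only solution which stays in such a set for all time is $1$. Taking limits of translates, we get $g(v,0)\to1$.

\begin{lemma}\label{notone}
If $\xi\ne0$, then $g(v,\xi)$ does not converge to $1$.
\end{lemma}

\begin{proof}
Suppose it does, and put $c=2\pi/|\xi|$. Then $\int(1-\cos\xi t)e^{-\delta t}d\mathsf a=o(1/\delta)$. Use the branches from the proof of Proposition~\ref{conv}, with $\eta$ small and fixed. Call a closed orbit \emph{bad} if its length is at distance more than $r$ from $c\ZZ$. Bad orbits contribute $o(1/\delta)$ to $\mathcal L(\delta)$.

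Fix $a'\in\mathcal A$. A closed orbit $\gamma$ arises from $O(T_\gamma)$ words of the form $a$ or $aa'$. So the branches $a$ for which either word gives a bad orbit contribute $o(1/\delta)$ to $\int e^{-\delta t}d\mathsf b$. The whole integral is at least a positive constant times $1/\delta$. Hence, for some $a$, neither orbit is bad. It follows that $T_{a'}$ is within $O(r)$ of $c\ZZ$, uniformly in $a'$. Apply this to all large multiples of a periodic orbit through $Q\cap G_{4K}$. If $r$ is small, its period must belong to $c\ZZ$.

Now fix a periodic orbit $\gamma_0$ through $Q\cap G_{2K}$, and let $\gamma$ be any other periodic orbit in $\Lambda$. They lie in a common horseshoe. Let $\gamma_{k,m}$ be its periodic orbits which follow a fixed heteroclinic cycle, making $k$ turns near $\gamma$ and $m$ turns near $\gamma_0$.

For large $m$, these orbits pass through $Q\cap G_{4K}$ in the middle of the $m$ turns. Indeed, the backward orbit from there first has nearly the speed of $\gamma_0$ for a long time, and afterwards $e^{-\kappa t}$ is smaller than the minimal speed on the horseshoe. So their periods belong to $c\ZZ$. Since $T_{\gamma_{k+1,m}}-T_{\gamma_{k,m}}\to T_\gamma$ as $k\to\infty$, we get $T_\gamma\in c\ZZ$. This contradicts Lemma~\ref{lattice}.
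\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Since $g(v,0)\to1$, Vitali's theorem gives
\begin{equation}\label{near}
\delta\,\mathcal L(\delta(1+iy))\longrightarrow(1+iy)^{-1}\quad\text{locally uniformly in }y\in\RR .
\end{equation}
We claim that, for every $\xi_0$,
\begin{equation}\label{far}
\lim_{R\to\infty}\ \limsup_{\delta\to0}\ \sup_{R\delta\le|\xi|\le\xi_0}\delta\,|\mathcal L(\delta+i\xi)|=0 .
\end{equation}
By \eqref{ode}, for large $v$ the disc $|g|\le\frac34$ is trapping, and in it $\partial_v|g|\le-\frac14|g|+o(1)$. For small $|\xi|$, \eqref{near} places $g$ in this disc when $\delta=|\xi|$. This proves \eqref{far} near $\xi=0$.

For fixed $\xi\ne0$, Lemma~\ref{notone} gives a limit of translates of $g(\cdot,\xi)$ which is a solution other than $1$. Every such solution tends to $0$. So $g$ enters the interior of the disc at arbitrarily large times, for this $\xi$ and all nearby ones. Compactness proves \eqref{far}.

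Let $f$ be a Schwartz function whose Fourier transform is supported in $[-\xi_0,\xi_0]$, and take $\delta=1/T$. Then
\[
\frac1{T^2}\int f(t-T)e^{-t/T}d\mathsf a^{*3}(t)=\frac1{2\pi T^2}\int\hat f(-\xi)e^{i\xi T}\mathcal L(\delta+i\xi)^3\,d\xi .
\]
Since $\mathsf a$ has bounded mass on unit intervals, Plancherel's theorem gives $\int_{-\xi_0}^{\xi_0}|\mathcal L(\delta+i\xi)|^2d\xi=O(T)$. By \eqref{far}, the range $|\xi|\ge R/T$ is therefore negligible as $R\to\infty$. By \eqref{near}, the right side tends to
\[
\frac{\hat f(0)}{2\pi}\int_\RR\frac{e^{iy}}{(1+iy)^3}\,dy=\frac1{2e}\int f\,dt .
\]
The measures $T^{-2}e^{-t/T}\mathsf a^{*3}$ have uniformly bounded mass on unit intervals. By approximation, $T^{-2}\int f(t-T)\,d\mathsf a^{*3}\to\frac12\int f\,dt$ for every $f\in C_c(\RR)$.

Finally, $\mathsf a*(t\,\mathsf a)=\frac t2\,(\mathsf a*\mathsf a)$. Applying Proposition~\ref{conv} twice gives
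\[
\int f(t-T)\,d\mathsf a^{*3}(t)=\frac{T^2}2\int f(t-T)\,d\mathsf a(t)+o(T^2).
\]
This proves \eqref{goal}, and with it Theorem~\ref{C}. \qed

\end{document}
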